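\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Asymptotic formulae for the basis set error]{Asymptotic formulae for the basis set error of atoms and molecules}
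\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E$ be an eigenvalue below the essential spectrum of an atom with $N\geq2$ electrons, and let $E(L)$ be its variational approximation by orbitals of angular momentum at most $L$. We prove that $L^{2\ell+3}(E(L)-E)$ converges to an explicit limit, where $\ell$ is the order to which the eigenfunctions vanish when two electrons collide. The limit is positive in the absence of accidental degeneracy. This establishes the partial wave laws of Schwartz, Hill and Kutzelnigg--Morgan for every number of electrons. For molecules we show that the ground state energy computed with the best $M$ orbitals has error $(B+o(1))M^{-1-2\ell/3}$, and we compute $B$. The proofs treat the eigenfunction as the symbol of a Schur multiplier acting on the Coulomb kernel, and freeze this symbol on the diagonal.
\end{abstract}

\maketitle

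\tableofcontents

\section{Introduction and statement of main results}

\subsection{Background and main results}
Most computations of electronic structure begin by confining each electron to a subspace of $L_2(\R^3)$, the span of a basis set. The resulting error in the energy decays slowly, because eigenfunctions have cusps where two electrons meet \cite{Kato}. In practice the error is reduced by extrapolation \cite{HKKN}, and this requires an asymptotic law.

The standard law comes from the partial wave expansion of helium. Schwartz \cite{Schwartz} found, in second order perturbation theory, that discarding all angular momenta above $L$ costs an energy of order $L^{-3}$. Hill \cite{Hill} derived the first two terms for the variational energy of the helium ground state. Goddard \cite{Goddard} gave a rigorous treatment of the leading term for this state, under regularity assumptions on the eigenfunction. Kutzelnigg and Morgan \cite{KM}, again within perturbation theory, found the orders $L^{-5}$ for triplet pairs and $L^{-7}$ for singlet pairs of unnatural parity. To our knowledge, none of these laws has been proved for the Schr\"odinger eigenvalues of an atom with three or more electrons.

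Instead of prescribing the orbitals, one may prescribe their number $M$ and optimise them. This is the multiconfiguration method. Its minimisers were constructed by Friesecke \cite{Friesecke} and Lewin \cite{Lewin}, and its energies converge to the exact one. Regularity theory gives upper bounds for the error of particular discretisations, see \cite{Yserentant,GH}. Cioslowski and Strasburger \cite{CS} argued, without a mathematical proof, that for singlet states the error of any basis set is asymptotically at least an explicit multiple of $M^{-1}$. The closest rigorous asymptotic results concern density matrices rather than energies. Sobolev \cite{Sob1,Sob2} proved Weyl laws for the one-particle density matrix and the kinetic energy density operator. For eigenfunctions that vanish at collisions he proved faster decay \cite{Sob3}, and Fournais and Sobolev \cite{FS} recently obtained the asymptotics for totally antisymmetric ones.

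This leaves the following question:

\smallskip
\begin{center}
{\it what is the exact leading term of the basis set error for $N$ electrons?}
\end{center}
\smallskip

We answer it for partial waves and for optimal orbitals. Let $N\geq 2$, let $\mathcal R\subset\R^3$ be a finite non-empty set of nuclei with charges $Z_R>0$, and let
$$H=-\Delta+V,\qquad V(x)=-\sum_{j=1}^N\sum_{R\in\mathcal R}\frac{Z_R}{|x_j-R|}+\sum_{i<j}\frac1{|x_i-x_j|}.$$
This operator acts on functions from $\R^{3N}$ to $\Sigma:=(\mathbb C^2)^{\otimes N}$ that are antisymmetric under simultaneous permutations of positions and spins. A {\it spin sector} is the space of all square integrable antisymmetric functions, or its subspace with a prescribed total spin. For an {\it atom}, that is, for $\mathcal R=\{0\}$, we may also prescribe the total orbital angular momentum or the parity, or both. Any of the resulting spaces is called a {\it sector}.

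A {\it bound state} is an antisymmetric eigenfunction $\psi$ such that $\jb{x}^b\psi\in W^{2,2}$ for all $b$. Every eigenfunction belonging to a discrete eigenvalue in a sector is a bound state, by the Combes--Thomas argument \cite{CT}. The size of the basis set error is governed by the following quantities.

\begin{definition}\label{order def}
Let $\psi$ be a bound state. Call $(w,y)\in\R^3\times\R^{3N-6}$, $y=(x_3,\dots,x_N)$, regular if $w,x_3,\dots,x_N$ and the nuclei are pairwise distinct. The order $\ell(\psi)$ is the largest integer $\ell\geq0$ for which the finite limit
$$Y(w,y;z):=\lim_{t\downarrow0}t^{-\ell}\,\psi\Big(w+\frac{tz}2,w-\frac{tz}2,y\Big)$$
exists for all regular $(w,y)$ and all $z\in\R^3$. For a given $\ell\leq\ell(\psi)$ we set
$$\Phi(w,\omega):=\binom N2\int_{\R^{3N-6}}|Y(w,y;\omega)|^2dy,\qquad w\in\R^3,\ \omega\in\Sph.$$
For $N=2$ the variable $y$ and the integral are absent.
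\end{definition}

The order is always finite, and $\Phi\neq0$ exactly when $\ell=\ell(\psi)$, see Lemma \ref{expansion lemma}. Put $\gamma_\ell:=\frac{4^\ell(\ell!)^2}{\pi(2\ell+3)}$ and
\begin{equation}\label{constants}
\begin{split}
A(\psi)&:=\gamma_\ell\int_{\R^3\times\Sph}\Phi(w,\omega)\,|w\times\omega|^{2\ell+3}\,dw\,d\omega,\\
I_r(\psi)&:=\frac1{24\pi^3}\int_{\R^3\times\Sph}\Phi(w,\omega)^{\frac3{2r}}\,dw\,d\omega,\qquad r\in\{\ell+3,\ell+4\}.
\end{split}
\end{equation}
The quadratic form $A$ is used only for atoms. The convergence of these integrals is part of the results.

Let $P_L$ be the projection in $L_2(\R^3)$ onto angular momenta $0,\dots,L$, and let $\bP_L:=P_L^{\otimes N}$. For a sector $\cH$, let $E_1\leq E_2\leq\cdots$ be the min-max values of $H$ on $\cH$. Let $E_1(L)\leq E_2(L)\leq\cdots$ be those of its quadratic form restricted to $\bP_L\cH\cap W^{1,2}$. Our first main result is the partial wave law.

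\begin{theorem}\label{pw theorem}
Let $\cH$ be a sector of an atom. Let $E=E_{n+1}=\dots=E_{n+d}$ be an eigenvalue of multiplicity $d$ below the essential spectrum of $H$ on $\cH$, with eigenspace $\cN$. Let $\ell\geq0$ be an integer with $\ell\leq\ell(\psi)$ for all non-zero $\psi\in\cN$. Then
$$\lim_{L\to\infty}L^{2\ell+3}\big(E_{n+i}(L)-E\big)=a_i,\qquad 1\leq i\leq d,$$
where $a_1\leq\dots\leq a_d$ are the eigenvalues of the form $A$ on $\cN$.
\end{theorem}

For a subspace $U\subset W^{1,2}(\R^3)$ of finite dimension, let $E(U)$ be the infimum of the energy over unit vectors in $\cH\cap(U^{\otimes N}\otimes\Sigma)$. Set
$$E^{[M]}:=\inf\{E(U):\ \dim U\leq M\}.$$
Our second main result concerns these optimal energies.

\begin{theorem}\label{mc theorem}
Let $\cH$ be a spin sector of an atom or molecule. Suppose that the bottom $E$ of the spectrum of $H$ on $\cH$ is a discrete eigenvalue, with eigenspace $\cN$. Let $\ell\geq0$ be an integer with $\ell\leq\ell(\psi)$ for all non-zero $\psi\in\cN$. Then
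$$\lim_{M\to\infty}M^{1+\frac{2\ell}3}\big(E^{[M]}-E\big)=24\pi^3\gamma_\ell\min_{\psi\in\cN,\ \|\psi\|=1}I_{\ell+3}(\psi)^{2+\frac{2\ell}3}.$$
\end{theorem}

Suppose that there is no accidental degeneracy, in the sense that $\cN$ is irreducible under spin rotations and the spatial symmetries of the nuclei. The elements of order greater than a given number form, together with $0$, an invariant subspace. Hence all non-zero elements of $\cN$ have the same order. With $\ell$ equal to this order, {\it the limits in both theorems are strictly positive}. States of maximal spin have order at least $1$, and two-electron singlets of unnatural parity have order at least $2$. The exponents in \cite{KM} are the cases $\ell=0,1,2$ of Theorem \ref{pw theorem}.

The choice $\ell=0$ is always allowed, and then $\Phi$ is the on-top pair density
$$\Phi_\psi(w)=\binom N2\int_{\R^{3N-6}}|\psi(w,w,y)|^2dy.$$
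By Zhislin's theorem the ground state energy is a discrete eigenvalue when $N\leq\sum_RZ_R$ (see \cite{Friesecke} for a proof). Since $\int_{\Sph}|w\times\omega|^3d\omega=\frac34\pi^2|w|^3$, we obtain the following statement.

\begin{coro}
Let $2\leq N\leq\sum_RZ_R$, and let $E$ be the ground state energy on the space of all antisymmetric functions. With minima taken over normalised ground states,
$$\lim_{M\to\infty}M\big(E^{[M]}-E\big)=\frac{2}{9\pi^2}\min_\psi\Big(\int_{\R^3}\Phi_\psi(w)^{\frac12}dw\Big)^2,$$
and, for an atom,
$$\lim_{L\to\infty}L^3\big(E_1(L)-E\big)=\frac\pi4\min_\psi\int_{\R^3}|w|^3\Phi_\psi(w)\,dw.$$
\end{coro}

In Hartree units both constants are doubled. The first formula proves a lower bound of the kind predicted in \cite{CS} and shows that it is attained. For helium the second formula gives Hill's leading coefficient. We do not treat his second term, and we do not decide which order $\ell$ a given many-electron state has.

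The lower bound in Theorem \ref{mc theorem} rests on a Weyl law. Write $x=(x_1,\hat x)$, and let $\Op(u):L_2(\R^{3N-3};\Sigma)\to L_2(\R^3)$ be the operator with kernel $u(x_1,\hat x)$. In the same way, $\Op(\nabla_1u)$ maps into $L_2(\R^3;\mathbb C^3)$. Singular values are denoted by $\mu(n,\cdot)$, $n\geq0$.

\begin{theorem}\label{weyl theorem}
Let $\psi$ be a bound state, let $0\leq\ell\leq\ell(\psi)$, $s\in\{0,1\}$ and $r=\ell+4-s$. Then
$$\lim_{n\to\infty}n^{\frac{2r}3}\,N\mu\big(n,\Op(\nabla_1^s\psi)\big)^2=8\pi^24^\ell(\ell!)^2\,I_r(\psi)^{\frac{2r}3}.$$
\end{theorem}

For $s=0$ the numbers $N\mu(n,\Op(\psi))^2$ are the natural occupation numbers. The case $\ell=0$ is then Sobolev's theorem \cite{Sob1}, and the totally antisymmetric case with $\ell=1$ is treated in \cite{FS}. For $s=1$, a closely related operator is studied in \cite{Sob2,FS}. Taking $\ell=\ell(\psi)$ gives a non-zero leading term for every bound state.

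\subsection{Strategy and organisation of the paper}
The scheme of the proof resembles that in the work of Fan, Li, Sukochev and Zanin \cite{FLSZ} on Bessel--Riesz commutators. They express their operator as a Schur multiplier applied to a classical operator. Modulo the separable part of a weak Schatten class, they replace the symbol by its value on the diagonal. The approximation lemma of Birman and Solomyak then gives the asymptotics.

Here the classical operator is the Riesz potential with kernel $|x_1-x_2|^{-1}$, and the symbol is the eigenfunction itself. Two differences stand out. First, the Schatten exponents are $3/r\leq1$, outside the range of the multiplier theorems used in \cite{FLSZ}. We prove the multiplier estimate in weighted Sobolev spaces instead, and this also controls the energy norm. Second, the symbol may vanish on the diagonal, so we freeze its first non-zero Taylor polynomial. The frozen symbol has to be approximated only in a weighted $L_2$ norm. For this reason no expansion at triple collisions is needed.

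Several ingredients are not ours. The reduction of a density matrix to operators with homogeneous kernels is due to Sobolev \cite{Sob1}, and Schur multipliers were applied to density matrices by Hearnshaw \cite{Hearnshaw}. Weighted spaces of Kondratiev type were used for Coulomb eigenfunctions in \cite{ACN}, and wavelets refined near cusps in \cite{FHS}.

Section \ref{prelim} collects the tools. Section \ref{schur} contains the multiplier estimate, and Section \ref{model} uses it to compare a bound state with an explicit model. Theorem \ref{weyl theorem} is proved in Section \ref{weyl}. The two halves of Theorem \ref{mc theorem} are proved in Sections \ref{upper} and \ref{lower}, and Theorem \ref{pw theorem} in Section \ref{pw}. The appendix constructs two families of finite rank operators.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $\|\cdot\|$ for $L_2$ norms, $\jb x=(1+|x|^2)^{1/2}$, $e_k(x)=e^{ik\cdot x}$ and $D=-i\nabla$. The Fourier transform on $\R^3$ is $\hat f(k)=\int fe_{-k}$. We put $G=(1-\Delta)^{-1}$ on $\R^{3N}$. If $T$ acts on $L_2(\R^3)$, then $T^{(j)}$ is its action in the variable $x_j$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to constants. We often use the coordinates
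$$z=x_1-x_2,\quad w=\tfrac12(x_1+x_2),\quad y=(x_3,\dots,x_N),$$
in which $\Delta=2\Delta_z+\frac12\Delta_w+\Delta_y$.

Let $q$ be the form of $H-E$, where $E$ is the eigenvalue under consideration. By Hardy's inequality,
\begin{equation}\label{hardy V}
\|(V-E)f\|\lesssim\|f\|_{W^{1,2}},\qquad\big|q(f)-\|\nabla f\|^2\big|\lesssim\|f\|\,\|f\|_{W^{1,2}}.
\end{equation}
Suppose that $E$ lies below the essential spectrum in $\cH$. The spectral gap and \eqref{hardy V} give $c>0$ such that
\begin{equation}\label{coercive}
q(f)\geq c\|f\|_{W^{1,2}}^2
\end{equation}
for all $f\in\cH\cap W^{1,2}$ orthogonal to the eigenfunctions with eigenvalue at most $E$.

{\bf Convention}: {\it the integer $\ell\geq0$ is fixed, $\nu:=\ell+3$ and $a:=2\nu$. Every bound state considered has order at least $\ell$.}

\subsection{Weak Schatten class}
A compact operator $T$ lies in $\mathcal L_{p,\infty}$ if $\mu(n,T)=O(n^{-1/p})$, and in the separable part of this class if $\mu(n,T)=o(n^{-1/p})$. We also use the distance to operators of rank at most $M$ in the Hilbert--Schmidt norm,
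$$\tau_M(T):=\Big(\sum_{n\geq M}\mu(n,T)^2\Big)^{\frac12}=\inf_{\rank F\leq M}\|T-F\|_{\mathcal L_2}.$$
It satisfies
\begin{equation}\label{tau}
\tau_{M+M'}(T+T')\leq\tau_M(T)+\tau_{M'}(T'),\qquad\mu(2M,T)\leq M^{-\frac12}\tau_M(T).
\end{equation}
We need two results of Birman and Solomyak.

\begin{lemma}[{\cite[Section 11.6]{BSbook}}]\label{BS approx}
Let $0<p<\infty$, and let $T,T_j$ be compact operators. Suppose that the limits $c_j=\lim_nn^{1/p}\mu(n,T_j)$ exist and are finite, and that $\limsup_nn^{1/p}\mu(n,T-T_j)\to0$ as $j\to\infty$. Then $\lim_nn^{1/p}\mu(n,T)$ and $\lim_jc_j$ exist and coincide.
\end{lemma}

\begin{lemma}[\cite{BSpdo}]\label{BS weyl}
Let $T\geq0$ be a classical matrix pseudodifferential operator of order $-\beta<0$ on $\R^3$ with compactly supported kernel. Let $\mathsf n(x,k)$ be the number of eigenvalues of its principal symbol at $(x,k)$ that exceed $1$. Then
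$$\lim_{n\to\infty}n\,\mu(n,T)^{3/\beta}=(2\pi)^{-3}\int_{\R^6}\mathsf n(x,k)\,dx\,dk.$$
\end{lemma}

\subsection{Expansion at a collision}
Let $(w,y)$ be regular. By \cite[Theorem 1.4]{FHHS}, near the point $(w,w,y)$ an eigenfunction has the form
\begin{equation}\label{FHHS}
\psi=\psi^{(1)}+|x_1-x_2|\,\psi^{(2)},\qquad\psi^{(1)},\psi^{(2)}\text{ real analytic}.
\end{equation}
This is a local result. Its proof uses only that the other terms of $V$ are analytic near the point, so it covers molecules.

\begin{lemma}\label{expansion lemma}
A bound state has finite order. For $\ell\leq\ell(\psi)$, the function $Y$ is a harmonic homogeneous polynomial of degree $\ell$ in $z$, with coefficients smooth on the regular set. Locally uniformly on that set,
\begin{equation}\label{leading}
\psi(w+z,w,y)=Y(w,y;z)+O(|z|^{\ell+1}).
\end{equation}
Moreover, $Y\neq0$ if and only if $\ell=\ell(\psi)$.
\end{lemma}
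\begin{proof}
By \eqref{FHHS}, for small $z$ we have a convergent expansion $\psi=\sum_{j\geq0}\psi_j(w,y;z)$ with $\psi_j$ homogeneous of degree $j$ in $z$. It can be differentiated termwise for $z\neq0$. Suppose that all $\psi_j$ vanish identically. Then $\psi$ vanishes on an open set. Since $\psi$ is analytic outside the collision planes, whose complement is connected, it follows that $\psi=0$. Thus $\ell(\psi)$ is finite, it is the first index with $\psi_j\not\equiv0$, and $Y=\psi_\ell$.

The terms of degree $\ell-2$ in the equation $H\psi=E\psi$ give $\Delta_zY=0$ for $z\neq0$. Hence $Y$ is a harmonic polynomial. Replacing $w$ by $w+z/2$ in the expansion gives \eqref{leading}.
\end{proof}

\subsection{Weighted Sobolev spaces}
For $x\in\R^3$ let $\rho(x):=\min\{1,\operatorname{dist}(x,\mathcal R)\}$. For $m\geq0$ and $s\in\{1,2\}$, define
$$\|u\|_m:=\sum_{|\alpha|\leq m}\big\|\jb{x_1}^a\rho(x_1)^{|\alpha|}\partial_{x_1}^\alpha u\big\|,\qquad\|u\|_{m,s}:=\sum_{|\beta|\leq s}\|\partial^\beta u\|_m.$$
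The derivatives $\partial_{x_1}^\alpha$ are taken in the open set $\{x_1\notin\mathcal R\}$, and $\partial^\beta$ involves all $3N$ variables. Let $\cK^m\subset L_2$ and $\cK^{m,s}\subset W^{s,2}$ be the corresponding Banach spaces. Since $\rho\leq1$,
$$\cK^{m,2}\subset\cK^{m+1,1}\subset\cK^{m+2}.$$
The first inclusion, together with Hardy's inequality for the term $\alpha=0$, gives
\begin{equation}\label{gain}
\sum_{|\alpha|\leq m+2}\big\|\jb{x_1}^a\rho(x_1)^{|\alpha|-1}\partial_{x_1}^\alpha u\big\|\lesssim\|u\|_{m,2}.
\end{equation}

\begin{lemma}\label{elliptic lemma}
Let $m\geq0$ and $V':=V-\sum_{j\geq2}|x_1-x_j|^{-1}$. The following maps are bounded:
\begin{enumerate}[{\rm(i)}]
\item $G:\cK^m\to\cK^{m,2}$;
\item $V':\cK^{m,2}\to\cK^{m+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Cutting off near $x_1\in\mathcal R$ and near infinity, and then mollifying, shows that $C_c^\infty$ is dense in $\cK^m$. As $G$ preserves the Schwartz class, it suffices to prove $\|u\|_{m,2}\lesssim\|(1-\Delta)u\|_m$ for Schwartz functions $u$. The commutator $[\Delta,\jb{x_1}^b]$ has order one and coefficients $O(\jb{x_1}^{b-1})$. Induction on the integer $b$ therefore gives
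\begin{equation}\label{weighted base}
\|\jb{x_1}^au\|_{W^{2,2}}\lesssim\|\jb{x_1}^a(1-\Delta)u\|.
\end{equation}

Choose finitely many smooth functions $\vartheta_i$ on $\R^3$, bounded with all derivatives, such that $\sum_i|\vartheta_i|\asymp\rho$. Let $X^I$ denote a product of $|I|$ vector fields of the form $\vartheta_i(x_1)\partial_{x_{1,k}}$. The coefficient of $\partial_{x_1}^\alpha$ in $X^I$ is $O(\rho^{|\alpha|})$, because each of its terms contains at least $|\alpha|$ undifferentiated factors $\vartheta_i$. Also, each $\vartheta_i^{|\alpha|}\partial_{x_1}^\alpha$ is the top order part of some $X^I$. By induction on $m$,
$$\|u\|_m\asymp\sum_{|I|\leq m}\|\jb{x_1}^aX^Iu\|.$$
Let $P$ be a differential operator of order at most $2$ whose coefficients are bounded with all derivatives. Then $[X^I,P]=\sum_{|J|<|I|}P_JX^J$ with operators $P_J$ of the same kind. Taking $P=1-\Delta$, applying \eqref{weighted base} to $X^Iu$, and arguing by induction on $|I|$, we get
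$$\|\jb{x_1}^aX^Iu\|_{W^{2,2}}\lesssim\|(1-\Delta)u\|_m,\qquad|I|\leq m.$$
Taking $P=\partial^\beta$ shows that the sum of these norms dominates $\|u\|_{m,2}$.

(ii) A term of $V'$ that does not depend on $x_1$ commutes with $\partial_{x_1}^\alpha$. By Hardy's inequality in one of the other variables, it maps $\cK^{m+1,1}$ to $\cK^{m+1}$. The remaining terms are multiples of $|x_1-R|^{-1}$, whose derivatives of order $j$ are $O(\rho^{-1-j})$. For them the claim follows from the Leibniz rule and \eqref{gain}.
\end{proof}

Finally, we record a Hardy inequality of higher order. Let $\mathbb B:=\{t\in\R^3:|t|<\frac12\}$ and $j\geq1$. If $f\in W^{j,2}(\mathbb B)$ and $\partial^\alpha f(0)=0$ for $|\alpha|\leq j-2$, then
\begin{equation}\label{higher hardy}
\big\||t|^{-j}f\big\|_{L_2(\mathbb B)}\lesssim\|f\|_{W^{j,2}(\mathbb B)}.
\end{equation}
For $j=1$ this is the usual inequality. For $j\geq2$ we have $f(0)=0$, and the one-dimensional Hardy inequality along rays gives $(j-\frac32)\||t|^{-j}f\|\leq\||t|^{1-j}\nabla f\|$. The claim follows by induction.

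\section{Boundedness of Schur multipliers}\label{schur}

Let $\mathsf C(x_1,x_2)=|x_1-x_2|^{-1}$ be the Coulomb kernel. We regard a function $v$ on $\R^{3N}$ as a vector-valued symbol in $(x_1,x_2)$. The Schur multiplier $\mathfrak S_v$ sends $\mathsf C$ to the kernel
$$\mathfrak S_v(\mathsf C)(x)=\frac{v(x)}{|x_1-x_2|}.$$
In this section we show that the roughest part of this kernel depends only on a Taylor polynomial of $v$ on the diagonal.

Let $v\in\cK^{m,2}$. For almost every $\hat x=(x_2,y)$, the function $v(\cdot,\hat x)$ is of class $W^{m+2,2}$, hence $C^m$, near $x_2$. Let $J_mv(\hat x;z)$ be the Taylor polynomial of order $m$ of $z\mapsto v(x_2+z,\hat x)$ at $z=0$. For a function $J(\hat x;z)$ that is a homogeneous polynomial of degree $m$ in $z$, put
$$\|J\|_*^2:=\int_{\R^{3N-3}}\int_{\Sph}\jb{x_2}^{2a}\rho(x_2)^{2m+1}|J(\hat x;\omega)|^2\,d\omega\,d\hat x.$$

\begin{proposition}\label{freezing}
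Let $v\in\cK^{m,2}$. Suppose that $J=J_mv$ is homogeneous of degree $m$, possibly zero, for almost every $\hat x$. Then $\|J\|_*\lesssim\|v\|_{m,2}$. For every $0<h<\frac14$ there is a decomposition $\mathfrak S_v(\mathsf C)=f_0+f_1$ with
$$\|f_0\|_m\lesssim h^{\frac12}\|J\|_*,\qquad\|f_1\|_{m+1}\lesssim h^{-\frac12}\|J\|_*+\|v\|_{m,2}.$$
The constants do not depend on $v$ or $h$.
\end{proposition}
\begin{proof}
Fix $\eta\in C_c^\infty(\R^3)$, supported in the unit ball and equal to $1$ near $0$. Write $\varrho=\rho(x_2)$ and define
$$f_0:=\eta\Big(\frac z{h\varrho}\Big)\frac{J(\hat x;z)}{|z|},\qquad f_1:=\mathfrak S_v(\mathsf C)-f_0.$$
The norms to be estimated involve no derivatives in $\hat x$. We may therefore fix $\hat x$ and integrate over it at the end.

{\bf Step 1: the region $|z|\geq\varrho/2$.} Here $f_0=0$ and $\rho(x_1)\leq\varrho+|z|\leq3|z|$. The derivatives of $|z|^{-1}$ of order $j$ are thus $O(\rho(x_1)^{-1-j})$. By the Leibniz rule and \eqref{gain}, this region contributes $O(\|v\|_{m,2})$ to $\|f_1\|_{m+1}$.

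{\bf Step 2: rescaling the region $|z|<\varrho/2$.} Here $\rho(x_1)\asymp\varrho$ and $\jb{x_1}\asymp\jb{x_2}$. For a function $f$ write $\tilde f(t)=f(x_2+\varrho t,\hat x)$, $t\in\mathbb B$. The contribution of this region to $\|f\|_j^2$ is comparable to
\begin{equation}\label{rescaled}
\int\jb{x_2}^{2a}\varrho\,\|\varrho\tilde f\|_{W^{j,2}(\mathbb B)}^2\,d\hat x.
\end{equation}
The same change of variables in \eqref{gain} gives
\begin{equation}\label{rescaled v}
\int\jb{x_2}^{2a}\varrho\,\|\tilde v\|_{W^{m+2,2}(\mathbb B)}^2\,d\hat x\lesssim\|v\|_{m,2}^2.
\end{equation}
The Taylor polynomial of order $m$ of $\tilde v$ is $p(t)=\varrho^mJ(\hat x;t)$. Let $|p|$ be its norm in $L_2(\Sph)$, so that $\|J\|_*^2=\int\jb{x_2}^{2a}\varrho\,|p|^2d\hat x$. The Sobolev embedding gives $|p|\lesssim\|\tilde v\|_{W^{m+2,2}}$. With \eqref{rescaled v}, this proves the first assertion.

{\bf Step 3: estimates on $\mathbb B$.} We have
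$$\varrho\tilde f_0=\eta(t/h)\frac{p}{|t|},\qquad\varrho\tilde f_1=\big(1-\eta(t/h)\big)\frac{p}{|t|}+\frac{\tilde v-p}{|t|}.$$
The function $p/|t|$ is homogeneous of degree $m-1$. Hence
$$\Big\|\eta(t/h)\frac p{|t|}\Big\|_{W^{m,2}}\lesssim h^{\frac12}|p|,\qquad\Big\|\big(1-\eta(t/h)\big)\frac p{|t|}\Big\|_{W^{m+1,2}}\lesssim h^{-\frac12}|p|.$$
All derivatives of $\tilde v-p$ of order at most $m$ vanish at $0$. By \eqref{higher hardy},
$$\big\||t|^{|\alpha|-m-2}\partial^\alpha(\tilde v-p)\big\|_{L_2(\mathbb B)}\lesssim\|\tilde v\|_{W^{m+2,2}},\qquad|\alpha|\leq m+1.$$
The Leibniz rule then gives $\|(\tilde v-p)/|t|\|_{W^{m+1,2}}\lesssim\|\tilde v\|_{W^{m+2,2}}$. Derivatives computed for $t\neq0$ are weak derivatives on $\mathbb B$, since a point is removable for $W^{1,2}$ in dimension three. Inserting these bounds into \eqref{rescaled} and using \eqref{rescaled v} finishes the proof.
\end{proof}

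\begin{lemma}\label{regularity}
Let $\psi$ be a bound state. Then $\psi\in\cK^{\ell,2}$, $J_\ell\psi=Y$ and $\|Y\|_*<\infty$.
\end{lemma}
\begin{proof}
By definition, $\psi\in\cK^{0,2}$. Suppose that $\psi\in\cK^{m,2}$ with $m<\ell$. By \eqref{leading}, $J_m\psi=0$, so Proposition \ref{freezing} gives $\psi/|x_1-x_2|\in\cK^{m+1}$. By antisymmetry the same holds with any $x_j$, $j\geq2$, in place of $x_2$. Lemma \ref{elliptic lemma} now yields $\psi=G(E+1-V)\psi\in\cK^{m+1,2}$. Thus $\psi\in\cK^{\ell,2}$. The other assertions follow from \eqref{leading} and Proposition \ref{freezing}.
\end{proof}

\section{A connection between bound states and model kernels}\label{model}

The following seminorm plays the role of the distance to the separable part. For $u\in\cK^{\ell,2}$ set
$$[u]:=\limsup_{h\to0}\ \inf_{u=u_0+u_1}\Big(h^{-\frac12}\|u_0\|_{\ell,2}+h^{\frac12}\|u_1\|_{\ell+1,2}\Big)\in[0,\infty].$$
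It is subadditive and vanishes on $\cK^{\ell+1,2}$.

The permutations that preserve $\{1,2\}$ act on functions of $(w,y;z)$ with values in $\Sigma$. They permute the spins and the components of $y$, and the transposition $(12)$ replaces $z$ by $-z$. The function $Y$ is antisymmetric under this action.

We call $Y'$ {\it admissible} if it has the same antisymmetry and is a harmonic homogeneous polynomial of degree $\ell$ in $z$, with coefficients in the algebraic tensor product $C_c^\infty(\R^3)^{\otimes(N-1)}\otimes\Sigma$. Approximating the coefficients of $Y$ and antisymmetrising, we find admissible $Y'$ with $\|Y-Y'\|_*$ arbitrarily small. We define $\Phi'$, $A(Y')$ and $I_r(Y')$ by using $Y'$ in place of $Y$ in Definition \ref{order def} and \eqref{constants}.

\begin{lemma}\label{continuity}
The functionals $I_{\ell+3}$, $I_{\ell+4}$ and, for atoms, $A$ are finite and continuous with respect to $\|\cdot\|_*$.
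\end{lemma}
\begin{proof}
For an atom $|w|\leq\jb w\rho(w)$. Hence $A^{1/2}$ is a seminorm dominated by $\|\cdot\|_*$. Next, let $p=3/r\leq1$. Then $|I_r(Y)-I_r(Y')|\leq I_r(Y-Y')$, and H\"older's inequality gives
$$I_r(Y)\lesssim\|Y\|_*^p\Big(\int_{\R^3}\big(\jb w^{a}\rho(w)^{\ell+\frac12}\big)^{-\frac6{2r-3}}dw\Big)^{1-\frac p2}.$$
The integral converges because $2\ell+1<2r-3<2a$.
\end{proof}

Let $Y'$ be admissible, and let $\chi\in C_c^\infty(\R^3)$ be even and equal to $1$ near $0$. Put
$$b_{12}:=\chi(z)Y'(w,y;z),\qquad g_{12}:=\frac{|z|\,b_{12}}{4(\ell+1)}.$$
To define $b_{ij}$ and $g_{ij}$, apply a permutation taking $\{1,2\}$ to $\{i,j\}$ and multiply by its sign. The result does not depend on the permutation. The {\it model} associated with $(Y',\chi)$ is the antisymmetric function $g:=\sum_{i<j}g_{ij}$.

\begin{proposition}\label{connection}
Let $\psi$ be a bound state. Then $[\psi-g]\lesssim\|Y-Y'\|_*$, with a constant independent of $Y'$ and $\chi$.
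\end{proposition}
\begin{proof}
Since $Y'$ is harmonic, $\Delta_z(|z|Y')=2(\ell+1)Y'/|z|$. Therefore
$$(1-\Delta)g_{12}=-\mathfrak S_{b_{12}}(\mathsf C)+r_{12}.$$
Here $r_{12}$ is the sum of a $C_c^\infty$ function and of $|z|\chi(z)$ times a homogeneous polynomial of degree $\ell$ in $z$ with $C_c^\infty$ coefficients. Its derivatives of order at most $\ell+1$ are bounded, so $r_{12}\in\cK^{\ell+1}$. The same holds for each pair $\{1,j\}$, and we obtain
$$\psi-\sum_{j\geq2}g_{1j}=G\Big((E+1-V')\psi-\sum_{j\geq2}r_{1j}\Big)-\sum_{j\geq2}G\,\frac{\psi-b_{1j}}{|x_1-x_j|}.$$
The first term on the right lies in $\cK^{\ell+1,2}$ by Lemmas \ref{elliptic lemma} and \ref{regularity}. So do the functions $g_{ij}$ with $i,j\geq2$, which are smooth in $x_1$. The seminorm is invariant under permutations fixing $1$. Thus
$$[\psi-g]\leq(N-1)\big[G\,\mathfrak S_{\psi-b_{12}}(\mathsf C)\big].$$
Now $J_\ell(\psi-b_{12})=Y-Y'$. Decompose $\mathfrak S_{\psi-b_{12}}(\mathsf C)=f_0+f_1$ as in Proposition \ref{freezing}. By Lemma \ref{elliptic lemma},
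$$h^{-\frac12}\|Gf_0\|_{\ell,2}+h^{\frac12}\|Gf_1\|_{\ell+1,2}\lesssim\|Y-Y'\|_*+h^{\frac12}\|\psi-b_{12}\|_{\ell,2}.$$
It remains to let $h\to0$.
\end{proof}

We end this section by computing the symbol of the model. Regard $g_{12}$ as a function of $(x_1,x_2)$ with values in a finite-dimensional subspace of $L_2(\R^{3N-6};\Sigma)$, and write
$$g_{12}=(2\pi)^{-3}\int_{\R^3}e^{ik\cdot z}\sigma(w,k)\,dk.$$
For a harmonic homogeneous polynomial $p$ of degree $\ell$, one has $p(\partial_k)F(|k|^2)=2^\ell F^{(\ell)}(|k|^2)p(k)$. Hence, for $k\neq0$, the Fourier transform of $p/|z|$ equals $4\pi(-2i)^\ell\ell!\,p(k)|k|^{-2\ell-2}$. That of $|z|p/(4\ell+4)$ is obtained on dividing by $-2|k|^2$. The cutoff $\chi$ changes it by a function that decreases rapidly at infinity. Thus $\sigma$ is smooth and compactly supported in $w$, and for $|k|\geq1$ it differs from
$$\sigma_0(w,k):=-2\pi(-2i)^\ell\ell!\,Y'(w,\cdot\,;k)\,|k|^{-2\ell-4}$$
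by a function that decreases rapidly with all derivatives. In other words, $g_{12}$ is the kernel of a classical pseudodifferential operator of order $-\ell-4$, with Weyl symbol $\sigma$ and principal symbol $\sigma_0$. With $\hat k=k/|k|$,
\begin{equation}\label{symbol size}
N(N-1)\|\sigma_0(w,k)\|^2=8\pi^24^\ell(\ell!)^2\,\Phi'(w,\hat k)\,|k|^{-2\ell-8}.
\end{equation}
Integrating in $|k|$, we find for every positive measurable function $k_0$ on $\R^3\times\Sph$ that
\begin{equation}\label{tail integral}
\binom N2\int_{|k|>k_0(w,\hat k)}2|k|^2\|\sigma_0(w,k)\|^2\frac{dw\,dk}{(2\pi)^3}=\gamma_\ell\int_{\R^3\times\Sph}\Phi'\,k_0^{-2\ell-3}\,dw\,d\omega.
\end{equation}
Both main theorems come from \eqref{tail integral}. Partial waves correspond to $k_0=L/|w\times\omega|$. Optimal orbitals correspond to $k_0$ proportional to $\Phi^{1/(2\ell+6)}$.

\section{Proof of the spectral asymptotic}\label{weyl}

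Let $\Pi_h$ be the projections of Lemma \ref{wavelet lemma}, which have rank $O(h^{-3})$. Applying that lemma to $u_0$ with $m=\ell$ and to $u_1$ with $m=\ell+1$, we get
\begin{equation}\label{remainder approx}
\limsup_{h\to0}h^{s-\ell-\frac52}\big\|(1-\Pi_h^{(1)})u\big\|_{W^{s,2}}\lesssim[u],\qquad s\in\{0,1\}.
\end{equation}
Theorem \ref{weyl theorem} is the case $\Lambda=0$ of the next statement.

\begin{proposition}\label{weyl prop}
For every $\Lambda\geq0$, the formula of Theorem \ref{weyl theorem} holds with $\mathbf 1_{|D|>\Lambda}\Op(\nabla_1^s\psi)$ in place of $\Op(\nabla_1^s\psi)$.
\end{proposition}
\begin{proof}
{\bf Step 1: the model.} Let $T_j=\Op(g_{1j})$ and $T=\sum_{j\geq2}T_j$. The operator $\Op(g)-T$ has finite rank, and its range lies in $C_c^\infty$. For $i\neq j$ the kernel of $T_iT_j^*$ is
$$\int\big\langle g_{1i}(x,\hat x),g_{1j}(x',\hat x)\big\rangle_\Sigma\,d\hat x.$$
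The substitution $x_i=x-z$, $x_j=x'-z'$ shows that this is a $C_c^\infty$ function of $(x,x')$. By antisymmetry, $T_jT_j^*=T_2T_2^*$ for all $j$. Hence $NTT^*$ is a classical pseudodifferential operator with compactly supported kernel and with principal symbol \eqref{symbol size}. For $N(\nabla T)(\nabla T)^*$ this symbol is multiplied by the rank one matrix $kk^{\mathsf T}$.

In both cases the only eigenvalue of the principal symbol that can be non-zero is $c\,\Phi'(x,\hat k)|k|^{-2r}$, where $c=8\pi^24^\ell(\ell!)^2$. The set where it exceeds $1$ has volume $(2\pi)^3c^{3/(2r)}I_r(Y')$. By Lemma \ref{BS weyl},
$$\lim_{n\to\infty}n^{\frac{2r}3}N\mu\big(n,\Op(\nabla_1^sg)\big)^2=c\,I_r(Y')^{\frac{2r}3}.$$
The limit is unchanged if we insert the factor $\mathbf 1_{|D|>\Lambda}$. Indeed, $g$ has compact support, so $\mathbf 1_{|D|\leq\Lambda}\Op(\nabla_1^sg)$ factors through $\eta(D)\eta(x)$ for some $\eta\in C_c^\infty$. The latter operator has a Schwartz kernel, and hence rapidly decreasing singular values.

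{\bf Step 2: the remainder.} Let $u=\psi-g$. The operator $\Op(\nabla_1^s\Pi_h^{(1)}u)$ has rank $O(h^{-3})$. By \eqref{remainder approx} and Proposition \ref{connection},
$$\limsup_{M\to\infty}M^{\frac r3-\frac12}\tau_M\big(\Op(\nabla_1^su)\big)\lesssim\|Y-Y'\|_*.$$
Then \eqref{tau} gives $\limsup_nn^{r/3}\mu(n,\Op(\nabla_1^su))\lesssim\|Y-Y'\|_*$. The factor $\mathbf 1_{|D|>\Lambda}$ does not increase singular values. We let $Y'\to Y$ and apply Lemmas \ref{BS approx} and \ref{continuity}.
\end{proof}

\section{Proof of the upper bound}\label{upper}

In this section we construct orbitals that attain the limit in Theorem \ref{mc theorem}. We abbreviate $I=I_{\ell+3}$ and begin with the model.

\begin{lemma}\label{model approx}
Let $Y'$ be admissible and $\epsilon>0$. There are a cutoff $\chi$, subspaces $U_h\subset C_c^\infty(\R^3)$ and functions $v_h\in U_h^{\otimes N}\otimes\Sigma$ such that the model $g$ associated with $(Y',\chi)$ satisfies $\|g-v_h\|=O(h^{\ell+5/2})$ and
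$$\limsup_{h\to0}h^3\dim U_h\leq I(Y')+\epsilon,\qquad\limsup_{h\to0}\frac{\|\nabla(g-v_h)\|^2}{h^{2\ell+3}}\leq24\pi^3\gamma_\ell I(Y').$$
\end{lemma}
\begin{proof}
Let $B_0$ be a closed ball containing the support of $Y'$ in $w$. For $\delta>0$ let
$$\cD:=\big\{(w,t\omega):\ w\in B_0,\ \omega\in\Sph,\ 0\leq t\leq\Phi'(w,\omega)^{\frac1{2\ell+6}}+\delta\big\}.$$
This set is compact and invariant under $(w,\kappa)\mapsto(w,-\kappa)$. Its volume tends to $(2\pi)^3I(Y')$ as $\delta\to0$. Fix $\delta$ and then $\delta'>0$ so small that the closed $2\delta'$-neighbourhood $\cC$ of $\cD$ has volume less than $(2\pi)^3(I(Y')+\epsilon/2)$.

Choose a smooth function $0\leq\theta\leq1$, equal to $1$ on $\cD$ and supported in its $\delta'$-neighbourhood. Choose even smooth cutoffs $\chi$ and $0\leq\tilde\chi\leq1$, supported in $\{|z|<\delta'\}$, with $\chi=1$ near $0$ and $\tilde\chi\chi=\chi$. Then $g_{12}=g_{12}^<+g_{12}^>$, where
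\begin{align*}
g_{12}^<&:=(2\pi)^{-3}\tilde\chi(z)\int e^{ik\cdot z}\,\theta(w,hk)\,\sigma(w,k)\,dk,\\
g_{12}^>&:=(2\pi)^{-3}\tilde\chi(z)\int e^{ik\cdot z}\big(1-\theta(w,hk)\big)\sigma(w,k)\,dk.
\end{align*}
We split each $g_{ij}$ in the same way, using one fixed permutation for each pair.

{\bf Step 1: high frequencies.} The integrand of $g_{12}^>$ vanishes for $|k|\leq\delta/h$. By Plancherel's theorem in $z$,
\begin{equation}\label{tangential}
\|\partial_{w,y}^\beta g_{12}^>\|=O(h^{\ell+\frac52})\quad\text{for every }\beta.
\end{equation}
The term of $\nabla_zg_{12}^>$ that contains $\nabla\tilde\chi$ obeys the same bound. Therefore
$$\|\nabla g_{12}^>\|^2\leq\int_{(w,hk)\notin\cD}2|k|^2\|\sigma_0(w,k)\|^2\frac{dw\,dk}{(2\pi)^3}+O(h^{2\ell+4}).$$
By \eqref{tail integral} with $k_0=h^{-1}\big((\Phi')^{1/(2\ell+6)}+\delta\big)$,
$$\sum_{i<j}\|\nabla g_{ij}^>\|^2\leq24\pi^3\gamma_\ell I(Y')h^{2\ell+3}+O(h^{2\ell+4}).$$
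The cross terms are of lower order. Let $\{i,j\}\neq\{1,2\}$, say $1\notin\{i,j\}$. Since $\nabla_z=\nabla_{x_1}-\frac12\nabla_w$, the Laplacian is a polynomial in $\nabla_{x_1}$, $\nabla_w$ and $\nabla_y$. In $\langle\Delta g_{12}^>,g_{ij}^>\rangle$ we move all factors $\nabla_{x_1}$ to $g_{ij}^>$. Then \eqref{tangential} applies to both functions, and the inner product is $O(h^{2\ell+5})$.

{\bf Step 2: low frequencies.} Let $\Theta_h$ be the operators of Lemma \ref{window lemma} for the set $\cC$, chosen so that $\limsup h^3\rank\Theta_h\leq I(Y')+\epsilon$. The function $g_{12}^<$ is an integral over $|k|\lesssim h^{-1}$ of functions $c_{k,h}(x)e_k(x_1)e_{-k}(x_2)$, with amplitudes $c_{k,h}$ bounded in $C_c^\infty$. On the support of $c_{k,h}$, both $(x_1,hk)$ and $(x_2,-hk)$ belong to $\cC$.

We apply Lemma \ref{window lemma} to the amplitudes and to their first derivatives. It shows that $(1-\Theta_h^{(1)})g_{12}^<$ and $(1-\Theta_h^{(2)})g_{12}^<$ are $O(h^\infty)$ in $W^{1,2}$. Since $\Theta_h$ is uniformly bounded on $L_2$ and $W^{1,2}$, the same is true of $(1-\Theta_h^{(1)}\Theta_h^{(2)})g_{12}^<$.

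Let $U_h$ be spanned by $\ran\Theta_h$ and the finitely many tensor factors of $Y'$. Put $v_h=\sum_{i<j}\Theta_h^{(i)}\Theta_h^{(j)}g_{ij}^<$. Then $v_h\in U_h^{\otimes N}\otimes\Sigma$, and $g-v_h=\sum_{i<j}g_{ij}^>+O(h^\infty)$ in $W^{1,2}$. The lemma now follows from Step 1.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{mc theorem}]
Let $\psi\in\cN$ be a unit vector and $0<\epsilon<1$. The constants $C,C_1$ below may depend on $\psi$, but not on $\epsilon$ or $h$. Choose an admissible $Y'$ with
$$\|Y-Y'\|_*\leq\epsilon^{\ell+\frac52},\qquad I(Y')\leq I(\psi)+\epsilon.$$
Let $g$, $U_h$ and $v_h$ be given by Lemma \ref{model approx}, and let $u=\psi-g$. For $\Pi=\Pi_{h/\epsilon}$ we have
$$1-\Pi^{\otimes N}=\sum_{j=1}^N\Pi^{(1)}\cdots\Pi^{(j-1)}(1-\Pi^{(j)}).$$
The function $u$ is antisymmetric, and each $\Pi^{(j)}$ is uniformly bounded on $W^{1,2}$. By \eqref{remainder approx} and Proposition \ref{connection}, for small $h$,
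$$\|u-\Pi^{\otimes N}u\|_{W^{1,2}}\leq C\epsilon^{\ell+\frac52}(h/\epsilon)^{\ell+\frac32}=C\epsilon h^{\ell+\frac32}.$$

Put $U=U_h+\ran\Pi$. Then $\dim U\leq(I(\psi)+C_1\epsilon)h^{-3}$ for small $h$. Let $\phi$ be the orthogonal projection of $v_h+\Pi^{\otimes N}u$ onto $\cH$. This projection is built from permutations and spin operators. Hence it preserves $U^{\otimes N}\otimes\Sigma$, fixes $\psi$ and commutes with $\Delta$. For small $h$ we conclude that
$$\|\phi-\psi\|\leq C\epsilon h^{\ell+\frac32},\qquad\|\nabla(\phi-\psi)\|^2\leq\big(24\pi^3\gamma_\ell I(\psi)+C\epsilon\big)h^{2\ell+3}.$$
Since $q(\phi)=q(\phi-\psi)$ and $\|\phi\|\to1$, the estimate \eqref{hardy V} gives
$$E(U)-E\leq\big(24\pi^3\gamma_\ell I(\psi)+C\epsilon\big)h^{2\ell+3}.$$
Given a large $M$, choose $h$ so that $(I(\psi)+C_1\epsilon)h^{-3}=M$. Letting $M\to\infty$ and then $\epsilon\to0$, we obtain
$$\limsup_{M\to\infty}M^{1+\frac{2\ell}3}\big(E^{[M]}-E\big)\leq24\pi^3\gamma_\ell I(\psi)^{2+\frac{2\ell}3}.$$
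The minimum over $\psi$ is attained, by Lemma \ref{continuity}.
\end{proof}

\section{Proof of the lower bound}\label{lower}

We first show that the energy controls the high frequency part of the gradient with constant close to $1$.

\begin{lemma}\label{high frequency}
In the setting of Theorem \ref{mc theorem}, there is $C>0$ such that, for all $\Lambda\geq1$ and all $f\in\cH\cap W^{1,2}$ orthogonal to $\cN$,
$$N\big\|\mathbf 1_{|D_1|>\Lambda}\nabla_1f\big\|^2\leq(1+C\Lambda^{-1})\,q(f).$$
\end{lemma}
\begin{proof}
Let $f_>=\mathbf 1_{-\Delta>\Lambda^2}f$ and $f_<=f-f_>$. Both lie in $\cH$, so $q(f_<)\geq0$. Also $\|f_>\|\leq\Lambda^{-1}\|\nabla f\|$. By \eqref{hardy V},
$$q(f)=q(f_<)+q(f_>)+2\operatorname{Re}\langle Vf_<,f_>\rangle\geq\|\nabla f_>\|^2-C\Lambda^{-1}\|f\|_{W^{1,2}}^2.$$
Moreover, $\|\nabla f_>\|^2\geq\sum_j\|\mathbf 1_{|D_j|>\Lambda}\nabla_jf\|^2$, and the $N$ summands are equal. The lemma follows from \eqref{coercive}.
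\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{mc theorem}]
Put $\beta=\frac12+\frac\ell3$. Choose spaces $U_M$ of dimension at most $M$ and unit vectors $\phi_M\in\cH\cap(U_M^{\otimes N}\otimes\Sigma)$ with
$$q(\phi_M)=E^{[M]}-E+o(M^{-2\beta}).$$
Write $\phi_M=\psi_M+f_M$ with $\psi_M\in\cN$ and $f_M\perp\cN$. By the upper bound, $q(f_M)=q(\phi_M)\to0$. Hence $\|\psi_M\|\to1$ by \eqref{coercive}. We pass to a subsequence that realises the lower limit of $M^{2\beta}q(\phi_M)$ and along which $\psi_M$ converges to a unit vector $\psi\in\cN$.

Fix $\Lambda\geq1$ and write $S(u)=\mathbf 1_{|D|>\Lambda}\Op(\nabla_1u)$. The range of $\Op(\nabla_1\phi_M)$ lies in $\nabla U_M$, so $\rank S(\phi_M)\leq M$. By Lemma \ref{high frequency},
\begin{equation}\label{lower one}
N\tau_M(S(\psi_M))^2\leq N\|S(f_M)\|_{\mathcal L_2}^2\leq(1+C\Lambda^{-1})\,q(\phi_M).
\end{equation}
Summing the asymptotics of Proposition \ref{weyl prop} for $s=1$, we get
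\begin{equation}\label{lower two}
\lim_{M\to\infty}M^{2\beta}N\tau_M(S(\psi'))^2=24\pi^3\gamma_\ell I_{\ell+3}(\psi')^{2+\frac{2\ell}3},\qquad\psi'\in\cN.
\end{equation}

Let $\delta>0$ and $M'=\lceil\delta M\rceil$. Expand $\psi-\psi_M$ in a fixed basis of $\cN$. The coefficients tend to zero, so \eqref{tau} and \eqref{lower two} give $\tau_{M'}(S(\psi-\psi_M))=o(M^{-\beta})$. Hence
$$\tau_M(S(\psi_M))\geq\tau_{M+M'}(S(\psi))-o(M^{-\beta}).$$
Combining this with \eqref{lower one} and \eqref{lower two}, we find
$$(1+C\Lambda^{-1})\liminf_{M\to\infty}M^{2\beta}\big(E^{[M]}-E\big)\geq(1+\delta)^{-2\beta}\,24\pi^3\gamma_\ell I_{\ell+3}(\psi)^{2+\frac{2\ell}3}.$$
Letting $\delta\to0$ and $\Lambda\to\infty$ completes the proof of Theorem \ref{mc theorem}.
\end{proof}

\section{Proof of the partial wave asymptotic}\label{pw}

Throughout this section $\mathcal R=\{0\}$. Put $Q_L=1-P_L$ and $\bQ_L=1-\bP_L$. Let $\Omega_1,\Omega_2,\Omega_3$ be the components of $x\times\nabla$ on $\R^3$, and let $\mathbf L^2=-\sum_i\Omega_i^2$. All these operators commute with the Laplacian. Since $\mathbf L^2$ commutes with each $\Omega_i$ and exceeds $L^2$ on the range of $Q_L$,
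\begin{equation}\label{angular}
\|Q_Lf\|^2\leq L^{-2j}\sum_{|I|=j}\|\Omega^If\|^2,\qquad j\geq0.
\end{equation}
The sum is over all products of $j$ of the fields $\Omega_i$. The same inequality holds in the norm of $W^{1,2}(\R^{3N})$, with the operators acting on $x_1$.

\begin{lemma}\label{pw remainder}
Let $u\in\cK^{\ell,2}$ be antisymmetric. Then
$$\|\bQ_Lu\|\lesssim L^{-\ell-2}\|u\|_{\ell,2},\qquad\limsup_{L\to\infty}L^{\ell+\frac32}\|\bQ_Lu\|_{W^{1,2}}\lesssim[u].$$
\end{lemma}
\begin{proof}
The coefficient of $\partial^\alpha$ in $\Omega^I$ is $O(|x|^{|\alpha|})$, and $|x|\leq\jb x\rho(x)$. The commutator of $\Omega_i$ with a partial derivative is, up to sign, a partial derivative or zero. The fields $\Omega_i$ commute with radial cutoffs, so it does not matter that derivatives are computed away from the origin. Hence \eqref{angular} gives, for $m\leq\ell+1$, $s\in\{0,1\}$ and all $v\in\cK^{m,2}$,
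$$\|Q_L^{(1)}v\|_{W^{s,2}}\lesssim L^{s-m-2}\|v\|_{m,2}.$$
We apply this to $u$ with $s=0$, and with $s=1$ to the two parts of $u$ in the definition of $[u]$ for $h=1/L$. It remains to note that $\|\bQ_Lu\|_{W^{s,2}}^2\leq N\|Q_L^{(1)}u\|_{W^{s,2}}^2$ by antisymmetry.
\end{proof}

\begin{lemma}\label{wave packet}
Let $c$ be a smooth function on $\R^3$ with values in a Hilbert space, supported in a fixed ball. For every $j\geq0$ and $k\in\R^3$,
$$\|Q_L(ce_k)\|\lesssim\|c\|_{C^j}\min\{1,\jb k/L\}^j.$$
For every $\kappa\neq0$,
$$\lim_{L\to\infty}\|Q_L(ce_{L\kappa})\|^2=\int_{|x\times\kappa|>1}\|c(x)\|^2dx.$$
\end{lemma}
\begin{proof}
The first assertion follows from \eqref{angular}. For the second, let $\mu_L$ be the spectral measure of $L^{-2}\mathbf L^2$ in the vector $ce_{L\kappa}$. Direct differentiation shows that its $j$-th moment tends to $\int|x\times\kappa|^{2j}\|c(x)\|^2dx$. These limits are the moments of the image $\mu$ of $\|c(x)\|^2dx$ under $x\mapsto|x\times\kappa|^2$. As $\mu$ has compact support, $\mu_L\to\mu$ weakly. As $\mu$ has no atoms,
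$$\|Q_L(ce_{L\kappa})\|^2=\mu_L\big((1+L^{-1},\infty)\big)\to\mu\big((1,\infty)\big).$$
This is the second assertion.
\end{proof}

\begin{proposition}\label{pw tail}
For every bound state $\psi$,
$$\lim_{L\to\infty}L^{2\ell+3}\|\nabla\bQ_L\psi\|^2=A(\psi).$$
\end{proposition}
\begin{proof}
By Proposition \ref{connection} and Lemmas \ref{pw remainder} and \ref{continuity}, it suffices to prove that $L^{2\ell+3}\|\nabla\bQ_Lg\|^2\to A(Y')$ for every model $g$.

{\bf Step 1: one pair and one projection.} Let $\tilde\sigma$ be the left symbol of $g_{12}$, so that
$$\int g_{12}(x_1,x_2)e_k(x_2)\,dx_2=\tilde\sigma(x_1,k)e_k(x_1).$$
It has compact support in $x_1$ and order $-\ell-4$. For $|k|\geq1$, the difference $\tilde\sigma-\sigma_0$ has order $-\ell-5$. Moreover,
$$(|k|^2-\Delta_{x_1}-\Delta_y)(\tilde\sigma e_k)=(2|k|^2\tilde\sigma+\sigma_1)e_k$$
with a symbol $\sigma_1$ of order $-\ell-3$. Plancherel's theorem in $x_2$ gives
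$$\|\nabla Q_L^{(1)}g_{12}\|^2=\int\big\langle Q_L(\tilde\sigma e_k),Q_L\big((2|k|^2\tilde\sigma+\sigma_1)e_k\big)\big\rangle\frac{dk}{(2\pi)^3}.$$
By Lemma \ref{wave packet} with $j=\ell+3$, the region $|k|\leq1$ and the lower order terms contribute at most a multiple of
$$\int\jb k^{-2\ell-7}\min\{1,\jb k/L\}^{2\ell+6}dk=O(L^{-2\ell-4}).$$
Substituting $k=L\kappa$, we obtain
$$L^{2\ell+3}\|\nabla Q_L^{(1)}g_{12}\|^2=\int_{|\kappa|\geq1/L}2|\kappa|^2\big\|Q_L\big(\sigma_0(\cdot,\kappa)e_{L\kappa}\big)\big\|^2\frac{d\kappa}{(2\pi)^3}+O(L^{-1}).$$
By the same lemma, the integrand is $O(\min\{1,|\kappa|^{-2\ell-6}\})$ and converges pointwise. Dominated convergence and \eqref{tail integral} with $k_0=|w\times\omega|^{-1}$ give
\begin{equation}\label{one pair}
\lim_{L\to\infty}\binom N2L^{2\ell+3}\|\nabla Q_L^{(1)}g_{12}\|^2=A(Y').
\end{equation}

{\bf Step 2: summation over pairs.} Decompose functions according to the angular momenta $(l_1,\dots,l_N)$ of the electrons. This decomposition is orthogonal for the Dirichlet form.

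The function $g_{12}$ is $|z|$ times a $C_c^\infty$ function. It keeps this form under the generators of joint rotations of $(x_1,x_2)$ and under the generators of rotations of each $x_j$, $j\geq3$. The total angular momentum of the pair is at least $|l_1-l_2|$. Arguing as in \eqref{angular}, we see that the part of $g_{12}$ outside the set
$$\mathcal S_{12}:=\big\{|l_1-l_2|\leq\sqrt L,\ \ l_j\leq\sqrt L\text{ for }j\geq3\big\}$$
is $O(L^{-\infty})$ in $W^{1,2}$.

On $\mathcal S_{12}\cap\{\max_jl_j>L\}$, both $l_1$ and $l_2$ exceed $L-\sqrt L$. For $L>4$ the corresponding sets for different pairs are therefore disjoint, and
$$\|\nabla\bQ_Lg\|^2=\binom N2\|\nabla\bQ_Lg_{12}\|^2+O(L^{-\infty}).$$
For the same reason, with $L'=\lfloor L-\sqrt L\rfloor$,
$$\|\nabla Q_L^{(1)}g_{12}\|\leq\|\nabla\bQ_Lg_{12}\|\leq\|\nabla Q_{L'}^{(1)}g_{12}\|+O(L^{-\infty}).$$
Since $L'/L\to1$, the claim follows from \eqref{one pair}.
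\end{proof}

\begin{proof}[Proof of Theorem \ref{pw theorem}]
Put $\epsilon_L=L^{-2\ell-3}$. The projection $\bP_L$ preserves $\cH$ and tends strongly to the identity in $W^{1,2}$. Let $\psi\in\cN$, so that $q(\psi,\cdot)=0$. By \eqref{hardy V}, Lemmas \ref{regularity} and \ref{pw remainder}, and Proposition \ref{pw tail},
\begin{equation}\label{diagonal block}
q(\bP_L\psi)=q(\bQ_L\psi)=\epsilon_L\big(A(\psi)+o(1)\|\psi\|^2\big).
\end{equation}
The error is uniform in $\psi$, because these are quadratic forms on a space of finite dimension. For $f\in\bP_L\cH\cap W^{1,2}$ we have $q(\bP_L\psi,f)=-\langle\bQ_L\psi,Vf\rangle$. Hence, for every fixed $c>0$,
\begin{equation}\label{off diagonal block}
2|q(\bP_L\psi,f)|\leq CL^{-\ell-2}\|\psi\|\,\|f\|_{W^{1,2}}\leq\frac c2\|f\|_{W^{1,2}}^2+o(\epsilon_L)\|\psi\|^2.
\end{equation}

Let $\cN_-$ be the span of the eigenfunctions in $\cH$ with eigenvalue below $E$. It has dimension $n$. Let $\psi_1,\dots,\psi_d$ be an orthonormal basis of $\cN$ that diagonalises $A$, with $A(\psi_i)=a_i$. On $\cN_-+\cN$ the map $\bP_L$ is an isometry up to a factor $1+o(1)$.

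For large $L$ we have $q(f)\leq-c\|f\|_{W^{1,2}}^2$ on $\bP_L\cN_-$, with some $c>0$. Let $f\in\bP_L\cN_-$ and $\psi\in\operatorname{span}(\psi_1,\dots,\psi_i)$. By \eqref{diagonal block} and \eqref{off diagonal block}, and since $a_i\geq0$,
$$q(f+\bP_L\psi)\leq\epsilon_L(a_i+o(1))\|\psi\|^2\leq\epsilon_L(a_i+o(1))\|f+\bP_L\psi\|^2.$$
These vectors form a space of dimension $n+i$. Thus $E_{n+i}(L)-E\leq\epsilon_L(a_i+o(1))$.

For the reverse inequality, let $f\in\bP_L\cH\cap W^{1,2}$ be orthogonal to $\bP_L(\cN_-+\cN)$. Then $f$ is orthogonal to $\cN_-+\cN$, so \eqref{coercive} applies. For $\psi\in\operatorname{span}(\psi_i,\dots,\psi_d)$ we get
$$q(f+\bP_L\psi)\geq\frac c2\|f\|^2+\epsilon_L(a_i-o(1))\|\psi\|^2\geq\epsilon_L(a_i-o(1))\|f+\bP_L\psi\|^2.$$
These vectors form a subspace of codimension $n+i-1$ in $\bP_L\cH\cap W^{1,2}$. The min-max principle gives $E_{n+i}(L)-E\geq\epsilon_L(a_i-o(1))$.
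\end{proof}

\appendix

\section{Auxiliary operators of finite rank}

The first family approximates remainders. It has the right order of rank, and no sharp constant is needed.

\begin{lemma}\label{wavelet lemma}
There are orthogonal projections $\Pi_h$, $0<h<1$, in $L_2(\R^3)$ that have rank $O(h^{-3})$, have range in $W^{1,2}(\R^3)$, are uniformly bounded on $W^{1,2}(\R^3)$, and satisfy
$$\big\|(1-\Pi_h^{(1)})u\big\|_{W^{s,2}(\R^{3N})}\lesssim h^{m+2-s}\|u\|_{m,2},\qquad s\in\{0,1\},\ \ 0\leq m\leq\ell+1.$$
\end{lemma}
\begin{proof}
Take an orthonormal basis of $L_2(\R^3)$ made of compactly supported $C^2$ scaling functions at scale $1$ and wavelets at scales $1,\frac12,\frac14,\dots$, with the wavelets orthogonal to polynomials of degree at most $\ell+3$, see \cite{Daubechies,Meyer}. Each basis function $e$ is attached to a dyadic cube with centre $x_e$ and side $d_e$. It is supported in the concentric cube $Q_e$ of side $c_0d_e$, where $c_0\geq1$ is fixed. We have
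\begin{equation}\label{wavelet norm}
\|f\|_{W^{s,2}}^2\asymp\sum_ed_e^{-2s}|\langle f,e\rangle|^2,\qquad s\in\{0,1\}.
\end{equation}
Recall that $\nu=\ell+3$ and $a=2\nu$. Put
$$\lambda(x,d):=d\,(d+\rho(x))^{\frac1\nu-1}\jb x^{-2},\qquad\lambda_e:=\lambda(x_e,d_e).$$
Then $\lambda_e\asymp\lambda(x,d_e)$ for $x\in Q_e$, and $\lambda(x,2d)\geq2^{1/\nu}\lambda(x,d)$. Let $\Pi_h$ be the projection onto the span of the functions $e$ with $\lambda_e>h$. It is uniformly bounded on $W^{1,2}$ by \eqref{wavelet norm}.

If $\lambda_e>h$ and $x\in Q_e$, then $d_e\gtrsim h\rho(x)^{1-1/\nu}\jb x^2$. The cubes $Q_e$ of a given scale have bounded overlap. Hence
$$\rank\Pi_h\lesssim\int_{\R^3}\sum_{e:\,x\in Q_e,\ \lambda_e>h}d_e^{-3}\,dx\lesssim h^{-3}\int_{\R^3}\rho(x)^{\frac3\nu-3}\jb x^{-6}dx\lesssim h^{-3}.$$

Next, let $f$ be a function on $\R^3$, let $0\leq j\leq\nu-1$, and let
$$F:=\jb x^a\sum_{|\alpha|\leq j,\ |\beta|\leq s+1}\rho^{|\alpha|}|\partial^{\alpha+\beta}f|.$$
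We claim that
$$d_e^{-s}|\langle f,e\rangle|\lesssim\frac{d_e^{j+1}\jb{x_e}^{-a}}{(d_e+\rho(x_e))^{j}}\|F\|_{L_2(Q_e)}\lesssim\lambda_e^{j+1}\|F\|_{L_2(Q_e)}.$$
The second inequality holds because $j+1\leq\nu$. For $d_e=1$ the first is the Cauchy--Schwarz inequality. For $d_e<1$ we subtract a polynomial from $f$ and use Poincar\'e's inequality on $Q_e$. If $\rho(x_e)\leq2c_0d_e$, we take a polynomial of degree $s$. Otherwise $\rho\asymp\rho(x_e)$ on $Q_e$, and we take degree $j+s$. This proves the claim.

By \eqref{wavelet norm} and the geometric growth of $\lambda(x,d)$ in $d$,
$$\|(1-\Pi_h)f\|_{W^{s,2}}^2\lesssim\int_{\R^3}F(x)^2\sum_{e:\,x\in Q_e,\ \lambda_e\leq h}\lambda_e^{2j+2}\,dx\lesssim h^{2j+2}\|F\|^2.$$
We apply this for fixed $\hat x$ and integrate. The $L_2$ estimate of the lemma follows from the case $(s,j)=(0,m+1)$. The $W^{1,2}$ estimate follows from the case $(1,m)$ applied to $u$ and the case $(0,m)$ applied to $\nabla_{\hat x}u$.
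\end{proof}

The second family consists of windowed Fourier projections. Its rank is asymptotically given by a volume in phase space.

\begin{lemma}\label{window lemma}
Let $\cC\subset\R^3\times\R^3$ be compact and $\epsilon>0$. There are operators $\Theta_h$ with range in $C_c^\infty(\R^3)$, uniformly bounded on $L_2$ and on $W^{1,2}$, such that
$$\limsup_{h\to0}\,(2\pi h)^3\rank\Theta_h\leq|\cC|+\epsilon,\qquad\|(1-\Theta_h)(ce_k)\|_{W^{1,2}}=O(h^\infty).$$
The second estimate is uniform over all $c$ in a bounded subset of $C_c^\infty(\R^3)$ and all $k$ with $\supp c\times\{hk\}\subset\cC$.
\end{lemma}
\begin{proof}
Let $0<d<1$, and divide $\R^3$ into cubes $Q$ of side $d$. Let $Q^*$ be the concentric open cube of side $d^*=(1+d)d$. Choose $\chi_Q,\tilde\chi_Q\in C_c^\infty(Q^*)$ with $\sum_Q\chi_Q=1$ and $\tilde\chi_Q\chi_Q=\chi_Q$. Put
$$\cC_Q:=\{\kappa:\ (x,\kappa)\in\cC\text{ for some }x\in Q^*\}.$$
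Let $F_Q$ be the orthogonal projection in $L_2(Q^*)$ onto the span of the functions $e_\xi$ with $\xi\in\frac{2\pi}{d^*}\mathbb Z^3$ and $\operatorname{dist}(h\xi,\cC_Q)\leq d$. Define
$$\Theta_hf:=\sum_Q\tilde\chi_Q\,F_Q(\chi_Qf).$$
Only finitely many $\cC_Q$ are non-empty, and $F_Q$ is a contraction on periodic Sobolev spaces. Hence $\Theta_h$ is uniformly bounded on $L_2$ and $W^{1,2}$.

Let $\cC_Q'$ be the $2d$-neighbourhood of $\cC_Q$. Counting lattice points gives $(2\pi h)^3\rank F_Q\leq(1+d)^3|Q\times\cC_Q'|$ for small $h$. The sets $Q\times\cC_Q'$ are disjoint and lie in the $6d$-neighbourhood of $\cC$. Since $\cC$ is compact, the rank estimate holds if $d$ is small enough.

Finally, suppose that $\chi_Qc\neq0$. Then $hk\in\cC_Q$, so every frequency $\xi$ omitted by $F_Q$ satisfies $|\xi-k|>d/h$. The Fourier coefficients of $\chi_Qce_k$ decrease faster than any power of $|\xi-k|$, and $|k|=O(h^{-1})$. Thus $(1-F_Q)(\chi_Qce_k)=O(h^\infty)$ in $W^{1,2}(Q^*)$. Multiplying by $\tilde\chi_Q$ and summing over $Q$ gives the second estimate.
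\end{proof}

\begin{thebibliography}{99}

\bibitem{ACN} B. Ammann, C. Carvalho and V. Nistor, {\it Regularity for eigenfunctions of Schr\"odinger operators}, Lett. Math. Phys. {\bf 101} (2012), 49--84.

\bibitem{BSpdo} M. Sh. Birman and M. Z. Solomyak, {\it Asymptotic behavior of the spectrum of pseudodifferential operators with anisotropically homogeneous symbols}, I, II, Vestnik Leningrad. Univ. (1977), no. 13, 13--21; (1979), no. 13, 5--10.

\bibitem{BSbook} M. Sh. Birman and M. Z. Solomyak, {\it Spectral theory of self-adjoint operators in Hilbert space}, Reidel, Dordrecht, 1987.

\bibitem{CS} J. Cioslowski and K. Strasburger, {\it A universal power law governing the accuracy of wave function-based electronic structure calculations}, J. Phys. Chem. Lett. {\bf 13} (2022), 8055--8061.

\bibitem{CT} J.-M. Combes and L. Thomas, {\it Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. {\bf 34} (1973), 251--270.

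\bibitem{Daubechies} I. Daubechies, {\it Ten lectures on wavelets}, SIAM, Philadelphia, 1992.

\bibitem{FLSZ} Z. Fan, J. Li, F. Sukochev and D. Zanin, {\it Spectral asymptotic formula of Bessel--Riesz transform commutators}, arXiv preprint, November 2024.

\bibitem{FHS} H.-J. Flad, W. Hackbusch and R. Schneider, {\it Best $N$-term approximation in electronic structure calculations. I. One-electron reduced density matrix}, M2AN Math. Model. Numer. Anal. {\bf 40} (2006), 49--61.

\bibitem{FHHS} S. Fournais, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and T. \O. S\o rensen, {\it Analytic structure of many-body Coulombic wave functions}, Comm. Math. Phys. {\bf 289} (2009), 291--310.

\bibitem{FS} S. Fournais and A. V. Sobolev, {\it Eigenvalue asymptotics for the one-particle density matrix and one-particle kinetic energy density operator}, arXiv:2608.09570.

\bibitem{Friesecke} G. Friesecke, {\it The multiconfiguration equations for atoms and molecules: charge quantization and existence of solutions}, Arch. Ration. Mech. Anal. {\bf 169} (2003), 35--71.

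\bibitem{Goddard} B. D. Goddard, {\it Rate of convergence of the configuration interaction model for the helium ground state}, SIAM J. Math. Anal. {\bf 41} (2009), 77--116.

\bibitem{GH} M. Griebel and J. Hamaekers, {\it Sparse configuration interaction for the electronic Schr\"odinger equation revisited: complete basis set limit complexity and quantum-encoding impact}, arXiv:2606.20385.

\bibitem{Hearnshaw} P. Hearnshaw, {\it Eigenvalue bounds for multi-particle reduced density matrices of Coulombic wavefunctions}, arXiv:2412.16073.

\bibitem{HKKN} T. Helgaker, W. Klopper, H. Koch and J. Noga, {\it Basis-set convergence of correlated calculations on water}, J. Chem. Phys. {\bf 106} (1997), 9639--9646.

\bibitem{Hill} R. N. Hill, {\it Rates of convergence and error estimation formulas for the Rayleigh--Ritz variational method}, J. Chem. Phys. {\bf 83} (1985), 1173--1196.

\bibitem{Kato} T. Kato, {\it On the eigenfunctions of many-particle systems in quantum mechanics}, Comm. Pure Appl. Math. {\bf 10} (1957), 151--177.

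\bibitem{KM} W. Kutzelnigg and J. D. Morgan III, {\it Rates of convergence of the partial-wave expansions of atomic correlation energies}, J. Chem. Phys. {\bf 96} (1992), 4484--4508.

\bibitem{Lewin} M. Lewin, {\it Solutions of the multiconfiguration equations in quantum chemistry}, Arch. Ration. Mech. Anal. {\bf 171} (2004), 83--114.

\bibitem{Meyer} Y. Meyer, {\it Wavelets and operators}, Cambridge University Press, Cambridge, 1992.

\bibitem{Schwartz} C. Schwartz, {\it Importance of angular correlations between atomic electrons}, Phys. Rev. {\bf 126} (1962), 1015--1019.

\bibitem{Sob1} A. V. Sobolev, {\it Eigenvalue asymptotics for the one-particle density matrix}, Duke Math. J. {\bf 171} (2022), 3481--3513.

\bibitem{Sob2} A. V. Sobolev, {\it Eigenvalue asymptotics for the one-particle kinetic energy density operator}, J. Funct. Anal. {\bf 283} (2022), 109604.

\bibitem{Sob3} A. V. Sobolev, {\it Eigenvalue estimates for the Coulombic one-particle density matrix and the kinetic energy density matrix}, arXiv:2506.16178.

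\bibitem{Yserentant} H. Yserentant, {\it Regularity and approximability of electronic wave functions}, Lecture Notes in Math. {\bf 2000}, Springer, Berlin, 2010.

\end{thebibliography}

\end{document}
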